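# Hurwitz numbers and maps of high genus: asymptotics uniform in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove explicit asymptotic equivalents for connected Hurwitz numbers, monotone Hurwitz numbers, triangulations, maps and dessins d'enfants when the genus g grows with the size n. One formula covers all five models, uniformly from g = 0 through the regime where g is proportional to n. We deduce the large genus asymptotics of the corresponding free energies. The results follow from a general theorem on positive quadratic recurrences.

## 1. Introduction

### 1.1 Five counting problems

Hahn, O'Callaghan and Wahl [HOW] show that in each fixed genus the coefficients of hypergeometric τ-functions have a common structure, whatever the weight G. We determine the size of the main examples when the genus is not fixed.

All surfaces are connected and oriented, of genus g. Put r = 2g−2+2n. We consider five families of numbers N(n,g).

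- **(H) Hurwitz numbers**, G = e^z. Here $N=nH_{g,n}/r!$, where $n!H_{g,n}$ counts the r-tuples of transpositions in $S_n$ that have product 1 and generate a transitive group.
- **(MH) Monotone Hurwitz numbers**, G = 1/(1−z). Here $N=n\vec H_{g,n}$, where $n!\vec H_{g,n}$ counts those tuples in which the larger entries of the transpositions weakly increase.
- **(Tri)** Rooted triangulations with 2n faces, loops and multiple edges allowed. Here G = 1+z, with profiles $2^{3n}$ and $3^{2n}$.
- **(Map)** Rooted maps with n edges, G = (1+z)².
- **(Des)** Rooted dessins d'enfants (bipartite maps) with n edges, G = (1+z)³.

### 1.2 Previous results

The asymptotics for fixed g are classical [BC, Gao, DYZ] and are governed by Painlevé I [BGR]. For fixed n and g → ∞, see [DYZ, ALR]. When both parameters grow, the best results were the following.

- Budzinski and Louf [BL] counted triangulations, and bipartite maps with prescribed face degrees, for g ∼ θn, up to a factor $e^{o(n)}$.
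- Chapuy, Louf and Walsh [CLW] reached this precision for *disconnected* Hurwitz numbers. They posed the connected case, even up to $e^{o(n)}$, as an open problem.
- Louf and Teyssier [LT] proved $H_{g,n}\sim 2\binom n2^r/n!^2$ when 2g/n − log n → ∞.
- Elvey Price, Fang, Louf and Wallner [EFLW] and Barazer and Louf [BaL] obtained equivalents for one-face and one-part models, whose recurrences are linear. An equivalent for triangulations with g/n → θ ∈ (0,½), where the recurrence is quadratic, is the subject of [EFLW, Conjecture 27].

The extended abstract [GK] states an equivalent of the form $(g!)^2\alpha\beta^n\gamma^{2g}$ for cubic maps. Its power of n disagrees with Theorem 1, and [EFLW] treats the question as open.

### 1.3 Results

Put $S(u)=\sinh(u/2)/(u/2)$ and v = u². The parameter u ranges over [0,∞) for (H) and over [0,1) otherwise. Define functions of u as follows.

| | $s$ | $x$ | $R$ | $\mathcal A$ |
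|---|---|---|---|---|
| H | $u$ | $te^{-t}$, $t=S(u)^{-2}$ | $\frac{\sqrt{t(1-t)}}{u}$ | $\int_0^u(1-S(w)^{-2})(w\coth\frac w2-2)\,dw$ |
| MH | $\frac{2u}{3-v}$ | $\frac{2(1-v)}{(3-v)^3}$ | $\frac12\sqrt{\frac{1-v}{3-v}}$ | $2\operatorname{artanh}u-3s$ |
| Tri | $\frac{2u(3-2v)}{3(1-v)}$ | $\frac{1-v}{4(3-2v)^{3/2}}$ | $\sqrt3$ | $s-2\operatorname{artanh}u$ |
| Map | $\frac{4u(3-v)}{(1-v)(3+v)}$ | $\frac{(1-v)(3+v)}{4(3-v)^2}$ | $\sqrt{\frac{1-v}{3+v}}$ | $s-4\operatorname{artanh}u$ |
| Des | $\frac{2u(3+v)}{1-v^2}$ | $\frac{1-v^2}{8}$ | $\frac{1-v}{2\sqrt{(1+v)(3+v)}}$ | $s-6\operatorname{artanh}u$ |

In each row $d\mathcal A=-s\,dx/x$. The function $\theta=\mathcal A/(2s)$ increases from 0 to ∞ in the first two rows, and from 0 to ½ in the others.

Define universal constants by $\omega_0=-1$ and

$$\omega_g=\frac{25(g-1)^2-1}{4}\,\omega_{g-1}+\frac12\sum_{h=1}^{g-1}\omega_h\omega_{g-h},$$

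$$E_g=\frac{2\sqrt\pi\,\omega_g}{\Gamma(\frac{5g-1}2)},\qquad \chi_g=\pi\sqrt{\tfrac2{15}}\Big(\frac{5g}{2e}\Big)^{g/2}E_g .$$

Then $\chi_1\approx0.975$, $\chi_2\approx0.985$ and $\chi_g\to1$.

**Theorem 1.** *Let n → ∞, and let g = g(n) ≥ 0 satisfy*

- *$g=o(n^{3/2})$ in case (H);*
- *$g=O(n)$ in case (MH);*
- *$(n-2g)/\log n\to\infty$ in cases (Tri), (Map) and (Des).*

*Define u by θ(u) = g/n. Then*

$$N(n,g)\sim\chi_g\,\frac{R\,s^2}{2\pi^{3/2}\sqrt{u\,\theta'(u)}}\;n^{-5/2}\Big(\frac n{es}\Big)^{2g}x^{-n}.\tag{1}$$

*For g = 0 the prefactor is read as its limit at u = 0.*

The range for (H) overlaps that of [LT]. Thus $H_{g,n}$ is now known asymptotically for every sequence g(n). The formula is accurate early: in case (H) it gives N(6,2) ≈ 6.85, against the true value 6.92.

**Corollary 2.** *In each model let $F_g(x)=\sum_nN(n,g)x^n/n$. For fixed u > 0, as g → ∞,*

$$F_g(x(u))\sim\frac{R(u)}{\sqrt{2\pi^3u\,\mathcal A'(u)}}\;\Gamma(2g-\tfrac52)\,\mathcal A(u)^{5/2-2g}.$$

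This is the one-instanton form of growth predicted for matrix models and Hurwitz theory by Mariño, Schiappa and Weiss [MSW].

**Corollary 3.** *If $r=\frac n2(\log n+\log\log n+\gamma+o(1))$, then $H_{g,n}\sim e^{-e^{-\gamma}}\cdot2\binom n2^r/n!^2$.*

We do not treat arbitrary weights G, nor genera outside the stated ranges.

**Method.** As in [EFLW], we compare the solution of a positive recurrence with an explicit approximate solution. To handle the nonlinearity, we first sum over g with weight $\hbar^{2g}$. We match the approximate solution to Painlevé I at $n\asymp\hbar^{-4/5}$, and a maximum principle carries the match to all larger n. A local limit theorem then recovers each genus.

Besides known recurrences and planar counts, we use the asymptotics of the formal solution $-\sum_g12^{-g}\omega_gy^{(1-5g)/2}$ of the Painlevé I equation $U^2-U''/6=y$ ([Ka]; see [GLM, Appendix A]):

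$$\omega_g\sim\sqrt{6/5}\;\pi^{-3/2}(5/4)^{2g}\,\Gamma(2g-\tfrac12).$$

Put $K=\sqrt{12/\pi}$. Stirling's formula gives $E_g\sim\frac K2\,5^{(1-g)/2}/\Gamma(\frac{g+1}2)$, and hence $\chi_g\to1$. Since $\sum_kw^k/\Gamma(1+k/2)\sim2e^{w^2}$ as w → +∞, it also gives

$$E(z):=\sum_gE_gz^g\sim Kze^{z^2/5}\qquad(z\to+\infty).\tag{2}$$

## 2. A general theorem

Let $a_1>0$. Let $c_{n,j}(\hbar)=c_{n,n-j}(\hbar)$ be power series in ħ² with nonnegative coefficients. Define $a_n(\hbar)=\sum_ga_{n,g}\hbar^{2g}$ by

$$a_n=\frac12\sum_{j=1}^{n-1}c_{n,j}\,a_ja_{n-j}\qquad(n\ge2).\tag{3}$$

Throughout, **s = ħn**, and c, C denote positive constants. Fix $s_*>0$. We assume the following, uniformly for $0\le s\le s_*$.

**(A1)** We have $c\le c_{n,j}(0)\le c_{n,j}(s_*/n)\le C$. For some η > 0,
$$|c_{n,j}(\hbar e^{i\psi})|\le c_{n,j}(\hbar e^{-\eta\psi^2})\qquad(|\psi|\le\pi/2).$$

**(A2)** There are power series $\alpha_j(s)$ in s² with nonnegative coefficients, and functions $\beta_j(s)=O(j)$, such that
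$$c_{n,j}(s/n)=\alpha_j(s)+\beta_j(s)/n+O(j^2/n^2)\qquad(j\le n/2),$$
$$c_{n,j}(0)=\alpha_j(0)+O(1/(n-j))\qquad(j<n).$$

**(A3)** $a_{n,0}\sim\kappa\rho^{-n}n^{-3/2}$ with κ, ρ > 0.

**(A4)** Put $P=\sum_j\alpha_j(s)a_{j,0}x^j$, $Q=\sum_j\beta_j(s)a_{j,0}x^j$ and $D=x\partial_x$. There are even real-analytic functions y and b > 0 on $[-s_*,s_*]$ with b(0) = 1, with $y\sim\lambda^2s^4$ at 0 for some λ > 0, and with y′ > 0 for s > 0. At $x=x(s):=\rho e^{-y(s)}$, s > 0, they satisfy

$$P=1,\qquad(1+sb'/b)\,DP=Q+\tfrac12sy'\,D^2P.\tag{4}$$

Define

$$f(s)=\int_0^1y(s\zeta)\,d\zeta,\qquad\theta(s)=\tfrac12sf'(s)=\tfrac12(y-f),\qquad z=z_n=\lambda\hbar^2n^{5/2},$$

$$\Phi_n(\hbar)=K\kappa\lambda\,\hbar^2n\,b(s)\,\rho^{-n}e^{nf(s)}.$$

Note that $d(2s\theta)=s\,dy$ and $z^2=\lambda^2ns^4$.

The function $P(s,\rho e^{-y})$ is convex in (log s, y) and decreasing in y, so y is convex in log s. It is strictly convex near s = 0. Hence θ′ > 0 for s > 0. Since $\theta\sim\frac25\lambda^2s^4$ at 0, we get $\theta\asymp s\theta'\asymp s^4$ on $(0,s_*]$.

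**Theorem 4.** *Assume (A1)–(A4).*

*(a) $a_n(\hbar)\sim\Phi_n(\hbar)$ as z → ∞, uniformly for $s\le s_*$.*

*(b) Fix $s_1<s_*$ and an integer d ≥ 0. As n → ∞, uniformly for integers g = nθ(s) with $0\le s\le s_1$,*

$$a_{n+d,g}\sim\chi_g\,\frac{K\kappa\lambda\,s^2b(s)}{\sqrt{\pi s\theta'(s)}}\;n^{-3/2}\Big(\frac n{es}\Big)^{2g}x(s)^{-n-d}.$$

## 3. Proof of Theorem 4

Replacing $a_n$ by $\rho^na_n$, we may assume ρ = 1. Put
$$\delta_n=a_n(\hbar)-a_{n,0}\ge0,\qquad p_j=\alpha_j(0)a_{j,0}.$$

Symmetry and (A2) give $\alpha_j(0)-\alpha_k(0)=O(1/j+1/k)$, so $\alpha_j(0)\to\alpha>0$. Letting s → 0 in P = 1 gives $\sum p_j=1$. As $p_j\sim\alpha\kappa j^{-3/2}$,

$$1-\sum_jp_je^{-j\tau}\sim\nu\sqrt\tau\quad(\tau\downarrow0),\qquad\nu=2\sqrt\pi\,\alpha\kappa.\tag{5}$$

Comparing terms of order s² in P(s,x(s)) = 1 now gives

$$\sum_ja_{j,0}\,[s^2]\alpha_j=\nu\lambda.\tag{6}$$

By (A1) and positivity, $c_{n,j}(\hbar)\le(1+Cs^2)c_{n,j}(0)$ and $[\hbar^{2k}]c_{n,j}=O_k(n^{2k})$. By Vitali's theorem, $n^{-2}[\hbar^2]c_{n,j}\to[s^2]\alpha_j$ for each fixed j.

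### 3.1 The Painlevé window

**Lemma 5.** *There is $s_0>0$ such that $\delta_n\le C\hbar^2n\,e^{Cns^4}$ whenever $s\le s_0$.*

*Proof.* Fix $\bar s\le s_0$ and put $\tau=L^2\bar s^4$. We prove $\delta_n\le M\hbar^2ne^{\tau n}$ for $n\le\bar s/\hbar$ by induction, choosing M, L and $s_0$ below. By (3),

$$a_n\le(1+Cs^2)\Big(a_{n,0}+\sum_jc_{n,j}(0)a_{j,0}\delta_{n-j}+C\sum_j\delta_j\delta_{n-j}\Big).$$

For τ ≤ 1, the tail of $(p_j)$ and (5) give $\sum_{j<n}p_je^{-\tau j}\le1-cn^{-1/2}-c\sqrt\tau$. The induction hypothesis and the second part of (A2) then give

$$\frac{\delta_n}{M\hbar^2ne^{\tau n}}\le\frac C{M\sqrt n}+(1+C\bar s^2)\Big(1-\frac c{\sqrt n}-cL\bar s^2+\frac Cn+CM\bar s^2\Big),$$

with c and C independent of M and L.

Choose $n_0$ so that $C/n\le c/(2\sqrt n)$ for $n>n_0$. Choose M ≥ 2C/c so large that the claim holds for $n\le n_0$. Then take L = C(M+1)/c and $s_0$ with $L^2s_0^4\le1$. For $n>n_0$ the right side is at most 1. Taking $\bar s=s$ proves the lemma. ∎

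**Lemma 6.** *For fixed g, $a_{n,g}\sim\kappa E_g\lambda^gn^{(5g-3)/2}$.*

*Proof.* Put $\gamma_g=(5g-1)/2$ and $\Omega_g=2\sqrt\pi\kappa\lambda^g\omega_g$. The claim reads $a_{n,g}\sim\Omega_gn^{\gamma_g-1}/\Gamma(\gamma_g)$, and it holds for g = 0.

Let g ≥ 1 and argue by induction. Lemma 5 at $\hbar=n^{-5/4}$ gives $a_{n,g}=O(n^{\gamma_g-1})$. Write the coefficient of $\hbar^{2g}$ in (3) as

$$a_{n,g}=\sum_{j<n}p_ja_{n-j,g}+r_n.$$

Replacing $c_{n,j}(0)$ by $\alpha_j(0)$ in the displayed sum contributes $O(n^{\gamma_g-2})$ to $r_n$. The rest of $r_n$ consists of sums over j of $([\hbar^{2k}]c_{n,j})\,a_{j,h}a_{n-j,h'}$, with k+h+h′ = g and h, h′ < g.

- If h, h′ ≥ 1, the sum is $O(n^{\gamma_g-3/2-k/2})$. For k = 0 it is a Riemann sum for a beta integral.
- If hh′ = 0, then k ≥ 1 and the sum is $O(n^{\gamma_g-1-k/2})$. By (6) and dominated convergence, the terms with k = 1 contribute $(1+o(1))\nu\lambda n^2a_{n,g-1}$.

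Therefore

$$r_n\sim\Big(\frac\alpha2\sum_{h=1}^{g-1}\Omega_h\Omega_{g-h}+\nu\lambda\gamma_{g-1}(\gamma_{g-1}+1)\Omega_{g-1}\Big)\frac{n^{\gamma_g-3/2}}{\Gamma(\gamma_g-\frac12)}=\frac{\nu\,\Omega_g\,n^{\gamma_g-3/2}}{\Gamma(\gamma_g-\frac12)},$$

where the equality is the recursion for $\omega_g$.

Let $(U_m)$ be the renewal sequence of $(p_j)$, so that $a_{n,g}=\sum_{m<n}U_mr_{n-m}$. By (5) and Karamata's theorem, $\sum_{m\le n}U_m\sim\sqrt n/(\nu\Gamma(3/2))$. Since $\gamma_g>3/2$, the difference $r_{n-m}/r_n-(1-m/n)^{\gamma_g-3/2}$ tends to 0 uniformly in m. A second beta integral gives the claim. ∎

Fix Z ≥ 1. Lemma 5 at z = 2Z bounds $n^{3/2}a_{n,g}(\lambda n^{5/2})^{-g}$ by $C_Z(2Z)^{-g}$ for large n. We may therefore sum Lemma 6 over g. As ħ → 0, uniformly for 1 ≤ z ≤ Z,

$$h_n:=\frac{a_n(\hbar)}{\Phi_n(\hbar)}=\frac{E(z)}{Kze^{z^2/5}}+o(1).\tag{7}$$

Combine this with (2), and with Lemma 5 for z ≤ 1. We obtain a constant M ≥ 2, *independent of Z*, such that

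$$\delta_n\le M\Phi_n\tag{8}$$

for $z_n\le Z$, once ħ is small enough in terms of Z.

### 3.2 The maximum principle

Let $\sum'$ denote a sum over 1 ≤ j ≤ n/2, with weight ½ at j = n/2. Put $w_{n,j}=c_{n,j}a_{j,0}\Phi_{n-j}/\Phi_n$. Then (3) becomes

$$h_n=\sum\nolimits'w_{n,j}h_{n-j}+\sum\nolimits'c_{n,j}\,\delta_j\,\frac{\Phi_{n-j}}{\Phi_n}\,h_{n-j}.\tag{9}$$

**Lemma 7.** *Put $\Delta=n^{-2}s^{-6}$. For n ≥ 2, z ≥ 1 and $s\le s_*$,*

$$\sum\nolimits'w_{n,j}=1+O(\Delta),\qquad\sum\nolimits'jw_{n,j}\ge cs^{-2},\qquad\sum\nolimits'c_{n,j}\frac{\Phi_j\Phi_{n-j}}{\Phi_n}=O(\Delta).$$

*Proof.* Put q = j/n and write $\Phi_{n-j}/\Phi_n=e^{-jy(s)+\xi}$. Taylor's formula gives

$$\xi=\tfrac12jq\,sy'-q(1+sb'/b)+O\big(q^2(1+js^4)\big)=O\big(q(1+js^4)\big).$$

Both $e^{-jy(s)}$ and $\Phi_{n-j}/\Phi_n$ are at most $Ce^{-jy(s/2)}\le Ce^{-cjs^4}$. Using $|e^\xi-1-\xi|\le\xi^2\max(1,e^\xi)$ and (A2), we get

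$$w_{n,j}=a_{j,0}x^j\Big[\alpha_j+\frac{\beta_j+\alpha_j\big(\frac12j^2sy'-j(1+sb'/b)\big)}n\Big]+O\big(n^{-2}j^{1/2}e^{-cjs^4}\big).$$

The errors sum to O(Δ). For j ≥ n/2 the main term itself satisfies the error bound, so we may sum it over all j ≥ 1. By (4) that sum is exactly 1. This proves the first estimate.

For $j\le\min(n/2,\lceil s^{-4}\rceil)$ we have $w_{n,j}\ge cj^{-3/2}$. Also z ≥ 1 gives $n\ge cs^{-4}$. The second estimate follows.

Finally, y is increasing and $s-\hbar j\ge s/2$, so

$$\frac{\Phi_j\Phi_{n-j}}{\Phi_n}\le C\hbar^2j\,\frac{b(s-\hbar j)}{b(s)}\exp\Big(-\frac1\hbar\int_0^{\hbar j}\big[y(\zeta+s/2)-y(\zeta)\big]d\zeta\Big).\tag{10}$$

The integrand is at least $cs^4$, because $y'(\zeta)\ge c\zeta^3$. Summing over j gives $O(\hbar^2s^{-8})=O(\Delta)$. ∎

*Proof of Theorem 4(a).* Let 0 < ε < 1, and let B be a constant fixed below independently of ε. By (2), choose Z ≥ 6 such that, for z ≥ Z/6, both $Bz^{-2}$ and $|E(z)/(Kze^{z^2/5})-1|$ are at most ε/3. We claim that for small ħ,

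$$|h_n-1|\le\varepsilon-Bz_n^{-2}\qquad(z_n\ge Z/6,\ s\le s_*).$$

For $z_n\le Z$ this follows from (7). Let $z_n>Z$ and argue by induction on n.

For j ≤ n/2 we have $z_{n-j}\ge2^{-5/2}Z\ge Z/6$, so the claim applies to $h_{n-j}$. Inequality (8) holds for every index j < n: we proved it for $z_j\le Z$, and otherwise it follows from $h_j\le2$. Moreover $z_{n-j}^{-2}\ge z_n^{-2}(1+5j/n)$. Hence (9) and Lemma 7 give

$$|h_n-1|\le\sum\nolimits'w_{n,j}(\varepsilon-Bz_{n-j}^{-2})+C\Delta\le\varepsilon-Bz_n^{-2}+C'\Delta-\frac{cB}{z_n^2\,ns^2}.$$

Here c and C′ do not depend on ε, B or Z. Since $z_n^2ns^2=\lambda^2/\Delta$, a large B closes the induction. ∎

The argument also proves (8) for all $n\le s_*/\hbar$ when ħ is small.

### 3.3 Extracting the genus

*Proof of Theorem 4(b).* Put ħ = s/n and $V=ns\theta'(s)/2$. Since nf = ny − 2g, the claim for g ≥ 1 is

$$a_{n+d,g}\sim\chi_g\,\hbar^{-2g}x^{-d}\,\Phi_n(\hbar)/\sqrt{2\pi V}.$$

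Passing to subsequences, we may assume that g is fixed or tends to infinity.

For fixed g ≥ 1 we have s → 0, z² → 5g/2 and V → 2g. The claim then reduces to Lemma 6, by the definition of $\chi_g$. For g = 0, statement (b) is (A3).

Let g → ∞, so that $V\asymp z^2\asymp g$. Define a random integer X by
$$\mathbb P(X=k)=a_{n+d,k}\hbar^{2k}/a_{n+d}(\hbar).$$
By (a), $a_{n+d}\sim\Phi_{n+d}\sim x^{-d}\Phi_n$. Thus, for τ → 0,

$$\log\mathbb Ee^{2\tau X}=n\big(f(se^\tau)-f(s)\big)+o(1)=2g\tau+2V\tau^2+O(V|\tau|^3)+o(1).\tag{11}$$

So the moment generating function of $(X-g)/\sqrt V$ converges to that of a standard Gaussian, and convergence in law follows.

By (A1) and induction, $|a_m(\hbar e^{i\psi})|\le a_m(\hbar e^{-\eta\psi^2})$ for m ≤ n+d. Applying (a) again gives

$$|\mathbb Ee^{2i\psi X}|\le Ce^{-cV\psi^2}\qquad(|\psi|\le\pi/2).\tag{12}$$

Dominated convergence in the Fourier inversion formula now gives $\mathbb P(X=g)\sim(2\pi V)^{-1/2}$. As $\chi_g\to1$, this is the claim. ∎

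## 4. The five models

We verify (A1)–(A4) for every $s_*<1$ in case (MH), and for every $s_*$ in the other cases.

### 4.1 The recurrences

**(H).** Put $a_{n,g}=nN(n,g)$ and d = 0. The Toda equation [Pa, Ok] reads
$$\sum_na_nx^n=x\exp\Big(\sum_nS(\hbar n)^2a_nx^n\Big).$$
Applying D gives (3), with $a_1=1$ and

$$c_{n,j}=\frac{jS(\hbar j)^2+(n-j)S(\hbar(n-j))^2}{n-1}.$$

With σ = S(s)², we have $\alpha_j=\sigma$ and $\beta_j=\sigma+j(1-\sigma-s\sigma')$.

**(MH).** Again put $a_{n,g}=nN(n,g)$ and d = 0. Write $\partial_k=k\,\partial/\partial p_k$ for the derivatives in the power sums. The series
$$e^F=\sum_\mu\frac{\dim\mu}{|\mu|!}\,s_\mu(p)\prod_{(i,j)\in\mu}\frac1{1-\hbar(j-i)}$$
is a KP τ-function [OS]. It satisfies the Virasoro constraints ([GGN]; [BCD, Theorem 2.7])

$$\partial_ke^F=\hbar\Big(\sum_{i+j=k}\partial_i\partial_j+\sum_ip_i\partial_{i+k}\Big)e^F+\mathbf 1_{k=1}e^F.$$

In this paragraph subscripts on F denote the derivatives $\partial_k$. Set $p_1=p$ and $p_i=0$ for i > 1. The constraints give

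$$F_1=1+\hbar pF_2,\qquad F_2=\hbar(F_{11}+F_1^2+pF_3),\qquad F_{12}=\hbar(pF_{22}+2F_3).$$

Use these to eliminate $F_2$, $F_3$ and $F_{22}$ from the KP equation $4F_{13}-3F_{22}=6F_{11}^2+F_{1111}$. For $F=\sum k_np^n$ and n ≥ 2, the result is

$$n^2\big(\hbar^{-2}-(n-1)^2\big)k_n=\sum_{i+j=n}ij(6ij-2n)k_ik_j.$$

Since $a_n=n^2\hbar^{2-2n}k_n$, this is (3) with $a_1=1$ and

$$c_{n,j}=\frac{12-4/j-4/(n-j)}{1-\hbar^2(n-1)^2}.$$

**The three map models.** Here d = 2. For n ≥ 1, let $a_{n+2,g}$ be $(3n+2)N(n,g)$, $(2n+1)N(n,g)$ and $nN(n,g)$ respectively. The recurrences of Goulden–Jackson [GJ], Carrell–Chapuy [CC] and Kazarian–Zograf [KZ, GW] take the following forms.

(Tri) With $a_1=\frac12$ and $a_2=2$, for n ≥ 3:
$$a_n=\frac{4(3n-4)}{n-1}\Big[(n-2)(3n-8)\hbar^2a_{n-2}+\sum_{i+j=n}a_ia_j\Big].$$

(Map) With $a_1=\frac23$ and $a_2=1$, for n ≥ 3:
$$a_n=\frac{2n-3}{n-1}\Big[(n-3)(2n-5)\hbar^2a_{n-2}+3\sum_{i+j=n}a_ia_j\Big].$$

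(Des) With $a_1=a_2=a_3=1$ and $a_4=6$, for n ≥ 5:
$$a_n=\frac{n-2}{n-1}\Big[\frac{6n-15}{n-3}a_{n-1}+\big(3+(n-3)^2\hbar^2\big)a_{n-2}+\sum_{\substack{i+j=n\\i,j\ge3}}\Big(6+\frac2{i-2}+\frac2{j-2}\Big)a_ia_j\Big].$$

Since $a_1$ and $a_2$ are constants, the linear terms can be absorbed into $c_{n,1}$ and $c_{n,2}$. The initial values are produced by suitable positive constants $c_{n,j}$. This puts all three recurrences in the form (3).

In all five models, (A2) and the first part of (A1) follow by inspection. The second part of (A1) follows from the inequalities

$$|S(\zeta)|\le S(\operatorname{Re}\zeta),\qquad|1-we^{2i\psi}|\ge1-w\cos2\psi,\qquad|1+we^{2i\psi}|\le1+w-\frac{2w\sin^2\psi}{1+w},$$

valid for w ≥ 0. In case (H), η = ½ works for every $s_*$.

### 4.2 Solving (4)

The classical planar numbers N(n,0) are, in order,

$$\frac{n^{n-2}}{n!},\quad\frac{2^n(3n-3)!}{(n-1)!\,(2n)!},\quad\frac{2\cdot4^n(3n)!!}{(n+2)!\,n!!},\quad\frac{2\cdot3^n(2n)!}{n!\,(n+2)!},\quad\frac{3\cdot2^{n-1}(2n)!}{n!\,(n+2)!}.\tag{13}$$

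They give (A3). Lagrange inversion gives the parametrisations of $A=\sum a_{n,0}x^n$ in the table below. It also gives $\sum a_{j,0}x^j/j=t-3t^2$ for (MH), and $\sum_{j\ge3}a_{j,0}x^j/(j-2)=t^3(1-3t)$ for (Des).

Along P = 1 we have $\partial_sP=y'DP$ and $\frac d{ds}DP=\partial_sDP-y'D^2P$. So with $\Psi=sb\sqrt{DP}$, the second equation in (4) is equivalent to

$$d\log\Psi=-\frac{Q+\frac12s\,\partial_sDP}{s\,\partial_sP}\,d\log x.\tag{14}$$

In the three map models put $W=36s^2x^2$, $4s^2x^2$ and $s^2x^2$ respectively. Then $s\partial_sP=\frac12s\partial_sDP=2W$. Expanding $c_{n,j}$ gives P and Q, and integrating (14) gives Ψ up to a constant factor.

| | $x$ | $A$ | $P$ | $-Q$ on $P=1$ | $\Psi$ |
|---|---|---|---|---|---|
| H | $te^{-t}$ | $t$ | $S(s)^2t$ | $s\partial_sDP$ | $\sqrt t$ |
| MH | $t(1-2t)^2$ | $t(1-2t)$ | $\frac{8t-12t^2}{1-s^2}$ | $\frac{4A+2s^2}{1-s^2}$ | $\frac A{\sqrt{1-s^2}}$ |
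| Tri | $\frac t8\sqrt{1-t}$ | $\frac t{16}$ | $\frac32t+W$ | $\frac13+\frac{14}3W$ | $t^{3/2}\sqrt{1-t}$ |
| Map | $t(1-3t)$ | $\frac23t-t^2$ | $8t-12t^2+W$ | $\frac12+\frac{11}2W$ | $t^2(1-3t)\sqrt{1-2t}$ |
| Des | $t(1-2t)$ | $x+x^2+t^3$ | $6t-9t^2+4t^3+W$ | $1-3x-4t^3+6W$ | $t^{5/2}(1-2t)(1-t)^{3/2}$ |

The curve P = 1 is parametrised by the functions s(u), x(u) of §1.3 on setting, in order,

$$t=S(u)^{-2},\quad\frac{1-v}{2(3-v)},\quad\frac{2(1-v)}{3-2v},\quad\frac{1-v}{2(3-v)},\quad\frac{1-v}4.$$

In each case s is odd in u and $s_u>0$. The derivatives $y_u=-x_u/x$ are

$$(1-t)\Big(\coth\frac u2-\frac2u\Big),\quad\frac{4u^3}{(1-v)(3-v)},\quad\frac{2u^3}{(1-v)(3-2v)},\quad\frac{16u^3}{(1-v)(9-v^2)},\quad\frac{4u^3}{1-v^2}.$$

Hence y is as required in (A4), with $\lambda^2=\frac1{288},\frac{27}{16},\frac1{96},\frac1{576},\frac1{1296}$. Since $d(2s\theta)=s\,dy=d\mathcal A$, the two definitions of θ agree.

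Substituting from the table gives, in each model,

$$x^{-d}\,b\,\sqrt{\frac{u\,s_u}s}=\frac\Psi{s\,x^d}\sqrt{\frac{u\,y_u}{s\,\partial_sP}}=\text{const}\cdot R(u).\tag{15}$$

Thus b is even, analytic and positive, and we normalise it by b(0) = 1. This verifies (A4).

Theorem 4(b) and (15) now prove (1) for u in any compact subset of its range, up to a constant factor that depends only on the model. At g = 0 the right side of (1) is $\frac{R(0)}{4\sqrt{3\pi}\,\lambda}n^{-5/2}\rho^{-n}$. The five constants are

$$\frac1{\sqrt{2\pi}},\quad\frac1{18\sqrt{3\pi}},\quad\sqrt{\frac6\pi},\quad\frac2{\sqrt\pi},\quad\frac3{2\sqrt\pi}.$$

They agree with Stirling's formula applied to (13), so the factor is 1. This proves Theorem 1 for (MH), and for the other models when s stays bounded.

## 5. The range s → ∞

By passing to subsequences, it remains to treat s → ∞ for (H) and the map models. Normalise ρ = 1 again. Put Λ = s for (H) and Λ = 1 for the map models. The explicit formulas give the following behaviour.

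- **(H).** The functions $y-s+2\log s$ and $\log b+s/2-\text{const}$ are exponentially small, as are their derivatives. So $g\asymp V\asymp ns$, and the hypothesis on g means $n\hbar^2\to0$.
- **Map models.** The functions $y-\log s$ and $\log b+k\log s$ are analytic in 1/s, for some k > 0. So is $s(1-2\theta)-k'\log s$, with k′ = 1, 2, 3. Thus $n-2g\asymp V\asymp\hbar^{-1}\log(\hbar n)$, and the hypothesis on g forces ħ → 0.

In both cases b is bounded. For s ≥ ½ and i = 1, 2, both $s^iy^{(i)}$ and $s^i(\log b)^{(i)}$ are O(Λ).

### 5.1 Extending Theorem 4(a)

Let s ≥ 1, let ħ be small, and put q = j/n ≤ ½. The formulas for $c_{n,j}$ give

$$c_{n,j}=O(\alpha_j),\qquad\beta_j=O(\alpha_j\Lambda j),\qquad c_{n,j}=\alpha_j+\beta_j/n+O(\alpha_j\Lambda^2q^2).$$

For (H) this uses that σ is increasing and $0\le\sigma',\sigma''\le\sigma$. In the proof of Lemma 7 we now have ξ = O(Λjq), with Taylor remainder O(Λjq²). We also have

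$$\alpha_j\max\big(e^{-jy},\,\Phi_{n-j}/\Phi_n\big)\le Ce^{-cj}.\tag{16}$$

For bounded j, this follows from P = 1 and ξ = O(1). For large j, it follows from $\alpha_j\le Ce^\Lambda$, $\Phi_{n-j}/\Phi_n\le e^{C\hbar j-jy(s/2)}$ and $y(s/2)\ge c\Lambda$. The bound on $\alpha_je^{-jy}$ holds for j > n/2 as well. The computation in Lemma 7 therefore gives

$$\sum\nolimits'w_{n,j}=1+O(\Lambda^2/n^2).$$

Next we show that, as long as (8) holds at the index j,

$$c_{n,j}\,\delta_j\,\Phi_{n-j}/\Phi_n\le C\Lambda^2n^{-2}e^{-cj}.\tag{17}$$

In (10) the ratio of the values of b is at most $e^{C\hbar j}$. The integrand is at least cΛ, because $y'\ge c\Lambda/s$ on [s/4, s].

- For (H), this proves (17) for large j, as $\hbar^2=\Lambda^2/n^2$. For bounded j, use (16) and $\Phi_j=O(\hbar^2)$.
- For the map models, $\delta_1=\delta_2=0$, and $c_{n,j}=O(1)$ for j ≥ 3. For ζ ≤ 2ħ the integrand is at least log s − C. This supplies a factor $s^{-2}$, and $\hbar^2s^{-2}=n^{-2}$.

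Let $\varepsilon_n=\max\{|h_k-1|:1/(2\hbar)\le k\le n\}$. By Theorem 4(a), $\varepsilon_n=o(1)$ for n ≤ 1/ħ. For larger n, as long as $\varepsilon_{n-1}\le1$, inequality (8) holds below n, and (9) gives
$$\varepsilon_n\le\varepsilon_{n-1}+C\Lambda^2/n^2.$$
These increments sum to O(nħ²) for (H) and to O(ħ) for the map models. Both tend to 0, so $a_n\sim\Phi_n$ in the required ranges.

### 5.2 Extending the local limit theorem

We have $n(s\partial_s)^3f=O(V)$. So (11) remains valid for $\tau=O(V^{-1/2})$, with an extra error O(Λ|τ|) = o(1). For (H), the proof of (12) is unchanged, since η = ½ works for all s and Λ = o(V).

It remains to prove (12) for the map models. Put $s_m=\hbar m$. For $s_m\ge1$, write the recurrence as

$$a_m=\ell_m\hbar^2a_{m-2}+\sum\nolimits'c_{m,j}(0)a_ja_{m-j},\qquad\ell_m\asymp m^2.$$

After division by $a_m$, its terms are the transition probabilities of a Markov chain. The chain makes either a *handle step* m → m−2 or a *j-step* m → m−j. By §5.1 and $y=\log s+O(1)$:

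- a 1-step has probability $\asymp1/s_m$;
- a j-step has probability $O(e^{-cj}/s_m)$;
- a handle step has probability at least $\max(c,\,1-C/s_m)$.

Put $\varphi_m=a_m(\hbar e^{i\psi})/a_m(\hbar)$, so that $|\varphi_m|\le1$ and $\varphi_1=1$. The recurrence says that $\varphi_m$ is the expectation of φ at the next state, multiplied by $e^{2i\psi}$ for a handle step and by $\varphi_j$ for a j-step.

Let $s_m>2$ and $k=\lceil s_m\rceil$. For small ħ we have 2k ≤ m/2. Run the chain from m until it first reaches a state m′ ≤ m−2k. Then m′ ≥ m/4, and the overshoot J = m−2k−m′ has uniformly exponential tails.

Consider two events, both of which end at m−2k.

1. The chain makes k handle steps.
2. The chain makes k−1 handle steps and two 1-steps, in any order.

Each has probability at least c. For the second, there are $\binom{k+1}2$ orders, each of probability at least $c/s_m^2$. The phases attached to the two events differ by $e^{2i\psi}$. Hence, for |ψ| ≤ π/2,

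$$|\varphi_m|\le\mathbb E|\varphi_{m'}|-c\psi^2|\varphi_{m-2k}|,$$

and the right side is a nonnegative combination of the $|\varphi_i|$ with i < m.

We claim that $|\varphi_m|\le(2/s_m)^\gamma$, where $\gamma=\eta'\psi^2/\hbar$ and η′ > 0 is a small constant. This is trivial for $s_m\le2$. For $s_m>2$,

$$\mathbb E(m/m')^\gamma\le\mathbb Ee^{16\eta'\psi^2(1+J)}\le1+C\eta'\psi^2.$$

By induction, $|\varphi_m|\le(2/s_m)^\gamma(1+C\eta'\psi^2-c\psi^2)$. This proves the claim when η′ is small.

Taking m = n+2 and using $V\asymp\hbar^{-1}\log s$ gives (12). The argument of §3.3 now applies, and Theorem 1 is proved. ∎

## 6. Proofs of the corollaries

**Corollary 2.** Fix $u_0>0$ and $u_1>u_0$. Put $x_0=x(u_0)$ and $n_i=g/\theta(u_i)$.

For $n\ge n_1$, formula (1) holds uniformly as g → ∞. The exponential part of the n-th term of $F_g(x_0)$ is $e^{\phi(n)}$, where

$$\phi(n)=2g\log\frac n{es}+n\log\frac{x_0}x,\qquad\phi'(n)=\log\frac{x_0}x,\qquad\phi''(n)=-\frac{\theta\,y_u}{n\,\theta_u}<0.$$

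The maximum is at $n_0$, and $e^{\phi(n_0)}=(2g/e\mathcal A)^{2g}$.

For $n<n_1$, use $a_{n+d,g}\le\hbar^{-2g}a_{n+d}(\hbar)$ with $\hbar=s_1/n$ and $s_1=s(u_1)$. By Theorem 4(a), the n-th term is at most
$$C(n/s_1)^{2g}e^{nf(s_1)}(x_0/\rho)^n.$$
This bound increases with n on $[1,n_1]$ and equals $Ce^{\phi(n_1)}$ at $n_1$. These terms are therefore exponentially negligible.

Laplace's method gives, with all functions evaluated at $u_0$,

$$F_g(x_0)\sim\frac{Rs^2}{\sqrt2\,\pi\sqrt{u\theta y_u}}\Big(\frac\theta g\Big)^3\Big(\frac{2g}{e\mathcal A}\Big)^{2g}.$$

Now use $\mathcal A=2s\theta$, $\mathcal A'=sy_u$ and $\Gamma(2g-\frac52)\sim\sqrt{2\pi}\,(2g)^{2g-3}e^{-2g}$. ∎

**Corollary 3.** In case (H),
$$y-s+2\log s=S(s)^{-2}+2\log(1-e^{-s})\sim s^2e^{-s}.$$
The integral of this function over (0,∞) is π²/3 − π²/3 = 0. Hence

$$f(s)+1=\tfrac s2-2\log s+2-(1+o(1))se^{-s},\qquad2\theta=\tfrac s2-2+O(s^2e^{-s}),$$

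where in the first display y stands for $-\log x$, and the term 1 in the second is $\log(1/\rho)$.

Put $s_0=4+4g/n=2(r+2)/n$. Then $s=s_0+O(n^{-1}\log n)$ and $nse^{-s}\to e^{-\gamma}$. The function $n(\frac s2-2\log s+2)+2g\log(n/s)$ is stationary at $s_0$, so replacing s by $s_0$ changes it by o(1). Formula (1) becomes

$$N(n,g)\sim e^{-e^{-\gamma}}\,\pi^{-3/2}s_0^{3/2}e^{-s_0/2}\,n^{-5/2}\,(en/s_0)^{r+2}(e/n)^{2n}.$$

By Stirling's formula this is equivalent to $e^{-e^{-\gamma}}\cdot2n\binom n2^r/(r!\,n!^2)$. ∎
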